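# A DOUBLY GENERATED UNIFORM ALGEBRA WITHOUT THE APPROXIMATION PROPERTY

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We show that every separable Banach space is complemented in $P(K)$ for some polynomially convex set $K\subset\mathbb C^2$. Hence $P(K)$ can fail the approximation property. We also obtain a smoothly bounded B-regular pseudoconvex domain in $\mathbb C^3$ whose algebra $A(\Omega)$ fails the Dunford–Pettis property.

## 1. Introduction and results

For a compact set $K\subset\mathbb C^n$, let $P(K)$ be the closure of the polynomials in $C(K)$. These are exactly the uniform algebras with $n$ generators. For a bounded domain $\Omega$, let $A(\Omega)$ consist of the functions in $C(\overline\Omega)$ that are holomorphic in $\Omega$. A Banach space has the *approximation property* (AP) if its identity operator can be approximated uniformly on compact sets by operators of finite rank. It has the *bounded approximation property* (BAP) if these operators can be taken uniformly bounded. It has the *Dunford–Pettis property* if every weakly compact operator defined on it maps weakly null sequences to norm null sequences. All three properties pass to complemented subspaces. For $P(K)$, the AP is tied to the slice product problem [EIF]: if a continuous function on a product can be approximated by polynomials in each variable separately, can it be approximated in both at once?

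It is a classical problem to decide which of these properties are shared by the algebras of complex analysis. When $K\subset\mathbb C$, the algebra $P(K)$ has the AP (see [GAM]) and the Dunford–Pettis property [C-T]. If $\Omega$ is strongly pseudoconvex, then $A(\Omega)$ has the AP [SI1]. Bourgain [BOU] proved the Dunford–Pettis property for the ball and polydisc algebras. Li and Russo [L-R] extended this to strongly pseudoconvex domains and to pseudoconvex domains of finite type in $\mathbb C^2$; see also [SAC]. In the other direction, Milne [MIL] showed that every Banach space is complemented in some uniform algebra, so by Enflo's theorem [ENF] some uniform algebras fail the AP. His algebras, however, have an infinite dimensional ball in their spectrum and are not finitely generated. To our knowledge two questions have remained open. Does $P(K)$ have the AP for every compact $K\subset\mathbb C^n$? Does $A(\Omega)$ have the Dunford–Pettis property for every smoothly bounded pseudoconvex domain? We answer both in the negative.

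2020 *Mathematics Subject Classification.* 46J15, 46B28, 32E20, 32A38.

A uniform algebra is called *normal* if, for any two disjoint closed subsets of its spectrum, it contains a function equal to $0$ on one and to $1$ on the other. A smoothly bounded pseudoconvex domain is *B-regular* [SI2] if every boundary point is a peak point for the plurisubharmonic (psh) functions continuous on the closure. All Banach spaces below are complex.

We prove the following.

**Theorem 1.** *Let $E$ be a separable Banach space and let $\varepsilon>0$. There are a polynomially convex compact set $K\subset\mathbb C^2$ and linear maps $\iota:E\to P(K)$ and $\Lambda:P(K)\to E$ such that $\Lambda\iota$ is the identity and $\|\iota\|\,\|\Lambda\|\le1+\varepsilon$. Moreover, $P(K)$ is normal.*

This settles the first question, and the slice product problem for polynomial approximation, in the lowest possible dimension.

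**Theorem 2.** *There is a polynomially convex compact set $K\subset\mathbb C^2$ for which $P(K)$ fails the AP. It can be chosen so that some $f\in C(K\times K)$ satisfies $f(a,\cdot),\,f(\cdot,a)\in P(K)$ for all $a\in K$, while $f\notin P(K\times K)$.*

Pełczyński [PE1-2] constructed a space $\mathcal U$ with a basis in which every separable space with the BAP embeds as a complemented subspace.

**Theorem 3.** *There is a smoothly bounded, star-shaped, B-regular pseudoconvex domain $\Omega\subset\mathbb C^3$ such that $A(\Omega)$ is isomorphic to $\mathcal U$. In particular, $A(\Omega)$ contains a complemented copy of $\ell^2$ and fails the Dunford–Pettis property.*

The algebra in Theorem 3 has the BAP. We do not decide whether $A(\Omega)$ can fail the AP for a smoothly bounded pseudoconvex domain, or whether Theorem 3 holds in $\mathbb C^2$.

Our plan comes from Yu's construction [YU] of a B-regular domain with a boundary point that is not a peak point. Yu starts from McKissick's Swiss cheese, which is normal but still carries nontrivial representing measures. He places it in $\mathbb C^2$ by means of two generators, and then in the boundary of a Hartogs domain by a theorem of Catlin. We follow the same route with an infinite covering of a Swiss cheese, and what survives the removal of the holes is an $E$-valued functional. As in [MIL], this functional is a first Taylor coefficient at the origin of $E^*$. To make the algebra finitely generated, we replace the ball of $E^*$ by a family of lines and smooth out their crossing, one coordinate at a time and on widely separated scales. Towers of algebraic functions of this kind go back to Cole [COL] and Wermer [WER].

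## 2. The construction of the examples

We write $\Delta$ for the open unit disc, $\mathbb T$ for its boundary and $\|\cdot\|_S$ for the supremum norm on $S$. For compact $X\subset\mathbb C$, $R_0(X)$ is the ring of rational functions without poles on $X$, and $R(X)$ is its closure in $C(X)$. A uniform algebra is *regular* if, for each point of its spectrum and each neighborhood of that point, it contains a function that is nonzero at the point and vanishes off the neighborhood. Regular uniform algebras are normal [STO, Theorem 27.2].

**Lemma 1.** *Let $E$ be a separable infinite dimensional Banach space and let $0<\delta<1$. There is a uniform algebra $B$ such that*

(i) *there are linear maps $\iota:E\to B$ and $\Lambda:B\to E$ with $\Lambda\iota=\mathrm{id}$, $\|\iota\|\le1+2\delta$ and $\|\Lambda\|\le(1+3\delta)/(1-\delta)$;*

(ii) *$B$ is normal;*

(iii) *$B$ is generated by two elements.*

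Normality will come from McKissick's lemma [MCK], in the form given by Körner [KOR, Lemma 1.2]; see also [IZZ].

**Proposition 2.** *Let $D$ be an open disc and let $\alpha>0$. There is a sequence of open discs in $D$, lying within distance $\alpha$ of $\partial D$ and with sum of radii less than $\alpha$, with the following property. On the complement of their union, some sequence of rational functions with poles in these discs converges uniformly to a function that vanishes outside $D$ and has no zeros in $D$.*

We begin the proof of Lemma 1 by discretizing the dual ball. Choose biorthogonal sequences $e_j\in E$ and $e_j^*\in E^*$ such that $\|e_j\|=1$ and the $e_j$ span a dense subspace [L-T, §1.f]. Put $\beta_j=\|e_j^*\|\ge1$. Let $N_j=-N_j$ be a finite subset of $\overline\Delta$, with $d_j\ge2$ elements, such that every point of $\overline\Delta$ is within $\delta2^{-j}/\beta_j$ of $N_j$. Let $\sigma_j$ be the least distance between two points of $N_j$. Set

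$$\mathcal A=\{a\in E^*:\ \|a\|\le1+\delta,\quad a_j:=a(e_j)\in N_j\ \text{for all } j\}.$$

Then $\mathcal A=-\mathcal A$. Given $\xi\in E^*$ with $\|\xi\|\le1$, let $a_j$ be a point of $N_j$ nearest to $\xi(e_j)$. The functional $\xi+\sum(a_j-\xi(e_j))e_j^*$ belongs to $\mathcal A$ and is within $\delta$ of $\xi$. Thus

$$(1)\qquad \sup_{a\in\mathcal A}|a(x)|\ge(1-\delta)\|x\|,\qquad x\in E.$$

For numbers $\eta_j>0$ to be fixed shortly, consider the equations

$$(2)\qquad Q_j(\zeta,t):=\prod_{c\in N_j}(t-c\zeta)=\eta_j^{d_j}.$$

We call a solution $t$ a *$j$-root over $\zeta$*. Some factor in (2) has modulus at most $\eta_j$, so every $j$-root satisfies $|t|\le|\zeta|+\eta_j$. If $|\zeta|>2\eta_j/\sigma_j$, the discs $|t-c\zeta|<\eta_j$, $c\in N_j$, are disjoint, and $|Q_j|>\eta_j^{d_j}$ on their boundaries. By Rouché's theorem each of them contains exactly one $j$-root $\tau_{j,c}(\zeta)$, which is holomorphic in $\zeta$. The set $Z_j$ of points over which there is a multiple $j$-root is the zero set of a discriminant. It is therefore a finite subset of $\{0<|\zeta|\le2\eta_j/\sigma_j\}$.

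For $\zeta\notin Z_j$, let $\ell_{\zeta,t}$ be the Lagrange basis polynomials whose nodes $t$ are the $j$-roots over $\zeta$. Put $m_j(\zeta)=\max_{c\in N_j}\sum_t|\ell_{\zeta,t}(c\zeta)|$. This function is continuous off $Z_j$ and is at least $1$. For every polynomial $q$ of degree less than $d_j$,

$$(3)\qquad |q(c\zeta)|\le m_j(\zeta)\max_t|q(t)|,\qquad c\in N_j,$$

where the maximum is over the $j$-roots over $\zeta$. We claim that

$$(4)\qquad \lim_{\zeta\to b}|\zeta-b|\,m_j(\zeta)=0,\qquad b\in Z_j.$$

Indeed, $\ell_{\zeta,t}(c\zeta)$ is a locally bounded quantity divided by $\partial_tQ_j(\zeta,t)$. Suppose that $\partial_tQ_j$ vanishes at a point $(b,t_0)$ of the curve (2). Euler's identity gives $\partial_\zeta Q_j\ne0$ there. So the curve is locally a graph $\zeta=b+g(t)$, where $g$ vanishes to some finite order $k$ at $t_0$. On this graph $|\partial_tQ_j|=|\partial_\zeta Q_j|\,|g'(t)|$, which is comparable to $|\zeta-b|^{1-1/k}$. This proves (4).

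We now choose the $\eta_j$ by induction, together with radii $1=\rho_0>\rho_1>\cdots$. Write $M_0=1$ and $M_j=m_1\cdots m_j$. At step $j\ge1$, first take $\rho_j>0$ so small that

$$(5)\qquad \rho_j(2+2\beta_1+\dots+2\beta_j)\le1,\qquad Z_1\cup\dots\cup Z_{j-1}\subset\{|\zeta|>\rho_j\}.$$

Then $M_{j-1}$ is bounded on the circle $|\zeta|=\rho_j$. As $\eta_j\to0$, the $j$-roots converge to the distinct points $c\zeta$, uniformly on this circle. We can therefore take $\eta_j$ so small that

$$(6)\qquad \eta_j\beta_j\le\delta2^{-j},\qquad 2\eta_j/\sigma_j<\rho_j,$$

and so that, for $|\zeta|=\rho_j$, $c\in N_j$ and $\deg q<d_j$,

$$(7)\qquad |q(c\zeta)-q(\tau_{j,c}(\zeta))|\le\frac{\delta2^{-j}\rho_j}{M_{j-1}(\zeta)}\max_t|q(t)|.$$

By (5), $\rho_j\to0$. Let $A_j=\{\rho_{j+1}\le|\zeta|\le\rho_j\}$ for $j\ge0$. For $j\geq 1$, the set $Z_j$ lies in the interior of $A_j$, and $M_{j-1}$ is continuous on $A_j$.

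The Swiss cheese will have two kinds of holes. The holes of the first kind are open discs centered at the points of the sets $Z_j$. By (4), we can choose those centered on $Z_j$ to have disjoint closures in the interior of $A_j$, and to be so small that

$$(8)\qquad \sum_D\int_{\partial D}M_j(\zeta)\frac{|d\zeta|}{|\zeta|^2}\le2\pi\delta2^{-j}.$$

Let $G$ be the union of all holes of the first kind. Let $C_j$ be the supremum of $M_j(\zeta)/|\zeta|^2$ on $A_j\setminus G$; it is finite.

Next, list as $D_1,D_2,\dots$ the discs with rational center and radius whose boundary does not pass through $0$. Apply Proposition 2 to $D_k$ with $\alpha=\alpha_k<\frac12\operatorname{dist}(0,\partial D_k)$. The resulting discs are the holes of the second kind. Those coming from $D_k$ stay away from $0$ and can meet only a finite set of annuli $A_j$, which does not depend on $\alpha_k$. Taking the $\alpha_k$ small enough, we obtain

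$$(9)\qquad \sum_{j\ge0}\sum_D C_j\operatorname{length}(\partial D\cap A_j)\le2\pi\delta,$$

where $D$ runs over the holes of the second kind.

Let $X$ be $\overline\Delta$ with all the holes removed. Then $0\in X$, and $X$ misses every $Z_j$. By Proposition 2, $R(X)$ is regular. In particular, $X$ has no interior.

For a compact set $S\subset\overline\Delta$, define

$$Y_S=\{(\zeta,\xi)\in S\times E^*:\ \|\xi\|\le1+2\delta,\ \ \xi(e_j)\text{ is a $j$-root over $\zeta$ for all } j\}.$$

This is a compact space when $E^*$ carries the weak* topology. Put $Y=Y_X$ and $t_j(\zeta,\xi)=\xi(e_j)$. Let $\mathcal P$ be the set of polynomials in $t_1,t_2,\dots$, with coefficients in $R_0(X)$, that have degree less than $d_j$ in $t_j$ for each $j$. We multiply them modulo the equations (2), which are monic in $t$. Let $B$ be the closure of $\mathcal P$ in $C(Y)$. It is a separable uniform algebra.

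We need to know that the norm restriction in $Y_S$ leaves enough points. Let $\zeta\in A_j\cap S$ and $a\in\mathcal A$. For $i\le j$ let $s_i$ be *any* $i$-root over $\zeta$. For $i>j$ let $s_i=\tau_{i,a_i}(\zeta)$, which is defined by (6). Then

$$(10)\qquad (\zeta,\xi)\in Y_S,\qquad\text{where }\ \xi=\zeta a+\sum_i(s_i-a_i\zeta)e_i^*.$$

To see this, note that $\xi(e_i)=s_i$. Also $|s_i-a_i\zeta|$ is at most $\eta_i$ for $i>j$, and at most $2\rho_j+\eta_i$ for $i\le j$. So (5) and (6) give $\|\xi\|\le1+2\delta$ if $j=0$, and $\|\xi\|\le1+\delta$ if $j\ge1$.

We turn to (i). Define $(\iota x)(\zeta,\xi)=\xi(x)$. Then $\|\iota\|\le1+2\delta$ and $\iota e_j=t_j$, so $\iota$ maps $E$ into $B$. For $p\in\mathcal P$, let $c_0\in R_0(X)$ be the term free of the $t_i$, and let $c_i\in R_0(X)$ be the coefficient of the monomial $t_i$. Set

$$\Lambda p=\sum_{i\ge1}c_i(0)e_i.$$

The main point is the estimate

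$$(11)\qquad |c_0'(0)+a(\Lambda p)|\le(1+3\delta)\|p\|_Y,\qquad a\in\mathcal A.$$

Assume it for a moment. Applying it to $a$ and to $-a$ gives $|a(\Lambda p)|\le(1+3\delta)\|p\|_Y$. By (1), $\Lambda p$ depends only on $p|_Y$, and $\Lambda$ extends to $B$ with the norm stated in (i). Since $\Lambda t_j=e_j$, we have $\Lambda\iota=\mathrm{id}$.

To prove (11), let $H_n$ be the union of the first $n$ holes of the second kind, and put $X_n=\overline\Delta\setminus(G\cup H_n)$. Take $n$ so large that the coefficients of $p$ have no poles on $X_n$, and write $\|p\|_n$ for the supremum of $|p|$ on $Y_{X_n}$. These compact sets decrease to $Y$, so $\|p\|_n\to\|p\|_Y$. Choose $J\ge1$ so that $p$ involves only $t_1,\dots,t_J$, and so that the disc $|\zeta|\le\rho_J$ misses $\overline{H_n}$ and the poles of the coefficients. For $0\le j\le J$ define

$$F_j(\zeta)=p\big(\zeta;\ a_1\zeta,\dots,a_j\zeta,\ \tau_{j+1,a_{j+1}}(\zeta),\dots,\tau_{J,a_J}(\zeta)\big).$$

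This function is holomorphic near $A_j\cap X_n$. Apply (3) in each of the first $j$ variables, and then use (10). We obtain

$$(12)\qquad |F_j|\le M_j\|p\|_n\quad\text{on }A_j\cap X_n.$$

Let $\Gamma_j=X_n\cap\{|\zeta|=\rho_j\}$, oriented counterclockwise. For $j\ge1$ and $\zeta\in\Gamma_j$, let $q(t)$ be the expression defining $F_j(\zeta)$ with $a_j\zeta$ replaced by $t$. By (3) in the first $j-1$ variables and (10), we have $|q(t)|\le M_{j-1}(\zeta)\|p\|_n$ at every $j$-root $t$. Hence (7) gives

$$(13)\qquad |F_j-F_{j-1}|\le\delta2^{-j}\rho_j\|p\|_n\quad\text{on }\Gamma_j.$$

Now put

$$I_j=\frac1{2\pi i}\int_{\Gamma_j}F_j(\zeta)\frac{d\zeta}{\zeta^2}.$$

By (12), $|I_0|\le\|p\|_n$. At the other end, $\Gamma_J$ is a full circle and $F_J(\zeta)=p(\zeta;a_1\zeta,\dots,a_J\zeta)$ is holomorphic on the disc that it bounds. Therefore

$$I_J=F_J'(0)=c_0'(0)+a(\Lambda p).$$

For $j<J$, the set $A_j\cap X_n$ is bounded by $\Gamma_j$, $\Gamma_{j+1}$ and a finite union $\gamma_j$ of arcs of boundaries of holes. Cauchy's theorem yields

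$$I_{j+1}-I_j=\frac1{2\pi i}\int_{\Gamma_{j+1}}(F_{j+1}-F_j)\frac{d\zeta}{\zeta^2}-\frac1{2\pi i}\int_{\gamma_j}F_j\frac{d\zeta}{\zeta^2}.$$

Sum over $j$. By (13), the first integrals contribute at most $\delta\|p\|_n$. By (12), (8) and (9), the second ones contribute at most $2\delta\|p\|_n$. Thus $|I_J|\le(1+3\delta)\|p\|_n$. Letting $n\to\infty$ proves (11), and with it (i).

For (ii), we first identify the spectrum. A character $\chi$ of $B$ acts on $R_0(X)$ as evaluation at some $\zeta_0\in X$. The functional $\xi_0=\chi\circ\iota$ has norm at most $1+2\delta$, and $\xi_0(e_j)=\chi(t_j)$ is a $j$-root over $\zeta_0$. So $\chi$ is evaluation at $(\zeta_0,\xi_0)\in Y$, and the spectrum of $B$ is $Y$.

Let $y_0=(\zeta_0,\xi_0)\in Y$. Every neighborhood $U$ of $y_0$ contains a set of the form $\{|\zeta-\zeta_0|<r,\ |t_j-t_j(y_0)|<r\text{ for }j\le n\}$. Choose a disc $D$ centered at $\zeta_0$, of radius less than $r$, with the following property. For $j\le n$, the $j$-roots near $\overline D$ are given by distinct holomorphic functions $\theta_{j,1},\dots,\theta_{j,d_j}$, where $\theta_{j,1}(\zeta_0)=t_j(y_0)$ and $|\theta_{j,1}-t_j(y_0)|<r$ on $D$. Take $g\in R(X)$ with $g(\zeta_0)\ne0$ and $g=0$ off $D$. Consider

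$$g(\zeta)\prod_{j=1}^n\prod_{k=2}^{d_j}\big(t_j-\theta_{j,k}(\zeta)\big),$$

extended by zero for $\zeta\notin D$. It belongs to $B$, because each $\theta_{j,k}$ is a uniform limit of polynomials on $\overline D$. It is nonzero at $y_0$ and vanishes off $U$. Hence $B$ is regular, and (ii) follows.

For (iii), we show that the set $\{g\in B: f\in\mathbb C[\zeta,g]\}$ is dense in $B$ for each $f\in\mathcal P$. This is enough. Indeed, the sets $\{g:\operatorname{dist}(f,\mathbb C[\zeta,g])<1/m\}$ are then open and dense. Letting $f$ run over a countable dense subset of $\mathcal P$, we get from Baire's theorem a $g$ for which $\mathbb C[\zeta,g]$ is dense in $B$.

Fix $f,g_0\in\mathcal P$, both involving only $t_1,\dots,t_n$. The elements of $\mathcal P$ in these variables form a ring $\mathcal P_n$. As an $R_0(X)$-module it is free of rank $d=d_1\cdots d_n$, with the monomials as a basis. Let $W$ be the set of all $(\zeta,t_1,\dots,t_n)$ such that $\zeta\in X$ and each $t_j$ is a $j$-root over $\zeta$. It is an unramified $d$-sheeted covering of $X$. Distinct $j$-roots over points of $X$ are uniformly separated. So $v=\sum_{j\le n}\lambda_jt_j$ separates the points of every fiber of $W$, provided that the positive constants $\lambda_j$ decrease fast enough.

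The function $g_0+\lambda v$ fails to separate some fiber only if

$$\lambda=-\frac{g_0(y)-g_0(y')}{v(y)-v(y')}$$

for two points $y\ne y'$ of one fiber. Locally the right side is a holomorphic function of $\zeta$. The exceptional $\lambda$ thus lie in finitely many holomorphic images of compact pieces of $X$. Such an image is meager, since $X$ is nowhere dense and a nonconstant holomorphic function is a local homeomorphism off a discrete set. Hence, for some arbitrarily small $\lambda$, the function $g_1=g_0+\lambda v$ separates every fiber.

On each fiber, both the monomials and the powers $1,g_1,\dots,g_1^{d-1}$ are bases for the space of all functions. The matrix expressing these powers in terms of the monomials therefore has a determinant without zeros on $X$. So the powers form a basis of $\mathcal P_n$ over $R_0(X)$. Express $f$ and $g_1^d$ in this basis, and let $h\in\mathbb C[\zeta]$ be a common denominator of the coefficients that has no zeros on $X$. Then $f\in\mathbb C[\zeta,1/h,g_1]$, and $u=hg_1$ satisfies a monic equation of degree $d$ over $\mathbb C[\zeta]$.

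We now add a small pole, as in the proof that $R(X)$ is doubly generated [ROS] [STO, §24]. Let $g=g_1+\kappa/h^2$ with $\kappa\ne0$ small. Substitute $u=hg-\kappa/h$ in the monic equation and multiply by $h^{d-1}$. Every term then lies in $\mathbb C[\zeta,g]$, except possibly the term $(-\kappa)^d/h$. It follows that $1/h\in\mathbb C[\zeta,g]$. Hence $g_1$ and $f$ lie in $\mathbb C[\zeta,g]$ too. As $g$ can be taken arbitrarily close to $g_0$, this proves (iii), and Lemma 1 is established.

Theorem 1 follows at once. If $E$ is finite dimensional, replace it by $E\oplus_\infty c_0$. Choose $\delta$ with $(1+2\delta)(1+3\delta)/(1-\delta)\le1+\varepsilon$, and let $K\subset\mathbb C^2$ be the image of $Y$ under a pair of generators of $B$. Being the joint spectrum of the generators, $K$ is polynomially convex, and $P(K)$ is isometrically isomorphic to $B$ (see [STO]).

We next deduce Theorem 2. Let $E$ be a separable space without the AP [ENF]. Every compact subset of $E$ lies in the closed convex hull of a null sequence [L-T, §1.e]. So there are a null sequence $(x_n)$ in $E$ and a constant $\omega>0$ such that

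$$(14)\qquad \sup_n\|x_n-Tx_n\|\ge\omega\quad\text{for every operator $T$ of finite rank on }E.$$

Define $\Theta:E^*\to c_0$ by $\Theta\xi=(\xi(x_n))_n$, and let $V$ be the closure of its range. On bounded sets, $\Theta$ is continuous from the weak* topology to the norm topology. Theorem 1, applied to $E\oplus V$, gives a set $K$ and maps $\iota_1:E\to P(K)$ and $\iota_2:V\to P(K)$ with bounded left inverses $\Lambda_1$ and $\Lambda_2$. Since $E$ is complemented in it, $P(K)$ fails the AP.

For $a\in K$ let $\xi_a\in E^*$ be the functional $x\mapsto(\iota_1x)(a)$, and put

$$f(a,b)=(\iota_2\Theta\xi_a)(b).$$

The map $a\mapsto f(a,\cdot)$ is norm continuous from $K$ to $P(K)$, so $f$ is continuous. For fixed $b$, the functional $v\mapsto(\iota_2v)(b)$ on $V$ is given by a sequence $(\mu_n)\in\ell^1$. Thus $f(\cdot,b)=\iota_1(\sum\mu_nx_n)\in P(K)$.

Suppose that $f$ is within $\epsilon$ of a finite sum $\sum_kg_k(a)h_k(b)$, where $g_k$ and $h_k$ are polynomials. For fixed $a$, apply $\Lambda_2$ in the second variable and take the $n$-th coordinate. This gives

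$$\Big\|\iota_1x_n-\sum_k(\Lambda_2h_k)_n\,g_k\Big\|_K\le\epsilon\|\Lambda_2\|.$$

Applying $\Lambda_1$, we find that

$$\sup_n\Big\|x_n-\sum_k(\Lambda_2h_k)_n\,\Lambda_1g_k\Big\|\le\epsilon\|\Lambda_1\|\,\|\Lambda_2\|.$$

Each $\Lambda_2h_k$ can be approximated in $c_0$ by elements $\Theta u_k$ with $u_k\in E^*$. Taking $T=\sum_ku_k(\cdot)\Lambda_1g_k$ in (14), we conclude that $\omega\le\epsilon\|\Lambda_1\|\,\|\Lambda_2\|$. So $\epsilon$ cannot be arbitrarily small, and $f\notin P(K\times K)$. Theorem 2 is proved.

To pass from $K$ to a domain we use, as Yu does, the following result of Catlin [CAT] (see [YU, Proposition 2]).

**Proposition 3.** *Every polynomially convex compact set $K\subset\mathbb C^n$ is the zero set of a nonnegative $C^\infty$ psh function on $\mathbb C^n$ that is strictly psh off $K$.*

Let $K$, $\iota$ and $\Lambda$ be given by Theorem 1 for $E=\mathcal U$, and let $\phi$ be given by Proposition 3. Choose a smooth convex function $\psi\ge0$ on $[0,\infty)$ that is not identically zero and vanishes on an interval $[0,R^2]$, where $K\subset\{|z|<R\}$. For small $s>0$ set

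$$\Omega=\{(z,w)\in\mathbb C^2\times\mathbb C:\ r(z,w):=|w|^2+s\phi(z)+\psi(|z|^2)-1<0\}.$$

**Lemma 4.** *If $s$ is small enough, then $\Omega$ is a smoothly bounded B-regular pseudoconvex domain, and $t\overline\Omega\subset\Omega$ for $0\le t<1$. The map $\pi f=f(\cdot,1)|_K$ is a quotient map of $A(\Omega)$ onto $P(K)$.*

The set $\{r\le0\}$ lies over the compact ball $\{\psi(|z|^2)\le1\}$. Convexity gives $x\psi'(x)\ge\psi(x)$. Hence on $\{r=0\}$ we have

$$\frac{d}{dt}r(tz,tw)\Big|_{t=1}\ge2|w|^2+2\psi(|z|^2)-O(s)=2-O(s)>0.$$

Also $r(0,0)<0$ for small $s$. So the boundary is smooth, and each ray from the origin crosses it exactly once. The function $r$ is psh, and it is strictly psh where $z\notin K$. Thus $\Omega$ is pseudoconvex, and its weakly pseudoconvex boundary points lie in $K\times\mathbb T$.

By [SI2], to get B-regularity it suffices to show that every Jensen measure $\mu$ on $K\times\mathbb T$, for a point $(z_0,w_0)$, is the point mass. We use the argument of [YU]. Let $L\subset K$ be closed with $z_0\notin L$. Normality gives $g\in P(K)$ with $g(z_0)=1$ and $g=0$ on $L$. Approximating $g$ by polynomials, we get

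$$0\le\int\log(|g|+1/m)\,d\mu\le\log(\|g\|_K+1)-\mu(L\times\mathbb T)\log m$$

for all $m\ge1$. Thus $\mu(L\times\mathbb T)=0$, and $\mu$ is carried by $\{z_0\}\times\mathbb T$. Testing with $\operatorname{Re}(\overline{w_0}w)$ shows that $\mu$ is the point mass.

If $f\in A(\Omega)$ and $0<t<1$, then $f(\cdot,t)$ is holomorphic near $K$. It therefore lies in $P(K)$, by the Oka–Weil theorem. Letting $t\to1$ gives $\pi f\in P(K)$. The function $(1+w)/2$ peaks on $\overline\Omega$ exactly on $K\times\{1\}$. Multiplying $f$ by its powers shows that the norm of $f$ modulo $\ker\pi$ is $\|\pi f\|_K$. So the range of $\pi$ is closed. It contains the polynomials, and Lemma 4 follows.

It remains to prove Theorem 3. Since $K\times\{1\}$ is a peak set, $\ker\pi$ is an M-ideal in $A(\Omega)$ [HWW, Theorem V.4.2]. The Ando–Choi–Effros theorem [HWW, Theorem II.2.1] states that a bounded operator from a separable space with the BAP into the quotient of a Banach space by an M-ideal has a bounded linear lifting. So there is a bounded operator $\tilde\iota:\mathcal U\to A(\Omega)$ with $\pi\tilde\iota=\iota$. Then $\Lambda\pi\tilde\iota=\mathrm{id}$, and $\mathcal U$ is complemented in $A(\Omega)$.

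Conversely, the dilations $f\mapsto f(tz,tw)$, $0<t<1$, are contractions of $A(\Omega)$ that tend strongly to the identity as $t\to1$. Choose an open set $U$ with $t\overline\Omega\subset U\Subset\Omega$. The dilation by $t$ factors through the restriction map from $A(\Omega)$ to the Bergman space of $U$. This is a compact operator into a Hilbert space, and hence a norm limit of operators of finite rank. Thus the separable space $A(\Omega)$ has the BAP, and so it is complemented in $\mathcal U$.

Finally, the $\ell^2$-sum $\ell^2(\mathcal U)$ is separable, has the BAP, and is isomorphic to its own $\ell^2$-sum. Each of the spaces $A(\Omega)$ and $\mathcal U$ is complemented in $\ell^2(\mathcal U)$ and contains it as a complemented subspace. By Pełczyński's decomposition method (see [L-T, §2.a]), both are isomorphic to $\ell^2(\mathcal U)$. Hence $A(\Omega)\cong\mathcal U$. This space contains a complemented copy of $\ell^2$, which does not have the Dunford–Pettis property. Theorem 3 is proved.
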